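\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\sig}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\dm}{\diamond}
\newcommand{\one}{\mathbf 1}
\newcommand{\eqd}{\stackrel{d}{=}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
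\title{The directed landscape from its symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the directed landscape is, up to one scale parameter, the only random directed metric with independent increments that is local, stationary, shear invariant and $1{:}2{:}3$ scale invariant. The uniqueness holds subject to two regularity conditions: exponential tail bounds and coalescence of geodesics. The hypotheses mention no marginal law, no invariant measure and no exact formula. The invariance of Brownian motion, the Tracy--Widom law and the Airy sheet are all consequences.

The main step is a maximum principle. It shows that in any such metric, the mean bending of a geodesic is a constant multiple of the rate at which it branches from a competitor.
\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of L\'evy, a continuous process with stationary independent increments is a Brownian motion. This explains the universality of the Gaussian law without a computation: the hypotheses name no distribution, and they leave no room for a second limit.

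For random planar metrics, the role of Brownian motion should be played by the directed landscape $\cL$. It was constructed in \cite{DOV} as the scaling limit of Brownian last passage percolation, and it is expected to be the limit of every model in the Kardar--Parisi--Zhang (KPZ) class. Behind this expectation is the belief that the KPZ rescaling has only one local fixed point with the right symmetries. The purpose of this paper is to prove a theorem of L\'evy's type for $\cL$.

We first describe the results informally. Precise hypotheses are in Section \ref{S:results}.

\subsection{Characterizing the directed landscape: existing and new results}

The known descriptions of $\cL$ each begin from a solvable object. In \cite{DOV} it is the unique directed metric with independent increments and Airy sheet marginals. Dauvergne and Vir\'ag \cite{DV24} build it from independent Brownian motions by inverting a limit of the RSK correspondence. Dauvergne and Zhang reduce the required input to the KPZ fixed point.

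\begin{theorem}[Special case of Theorem 1.3, \cite{DZ}]\label{T:DZ}
Let $\cM$ be a random directed metric with independent increments. Suppose that for every finitely supported $h$ and all $s<t$, the function $\max_x[h(x)+\cM(x,s;\cdot,t)]$ has the same law as it has for $\cL$. Then $\cM\eqd\cL$.
\end{theorem}

Matetski, Quastel and Remenik \cite{MQR} conjectured that no such input is needed: the KPZ fixed point should be the only nontrivial local evolution that is $1{:}2{:}3$ scale invariant, stationary in space and skew time reversible. We prove a version of this conjecture for directed metrics.

\subsection{The main result: symmetry and independence determine \texorpdfstring{$\cL$}{L}}

\begin{theorem}[Main]\label{T:main}
Let $\cM$ be a random directed metric that has independent increments, is invariant under translations, shears and $1{:}2{:}3$ scaling, and is local in space. Suppose that it has exponential tails and that its geodesics coalesce. Then for some $\lambda>0$,
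\[
\cM(x,s;y,t)\eqd\lambda^2\cL(x/\lambda,s;y/\lambda,t)
\]
as functions of $(x,s;y,t)$. Conversely, each of these rescalings of $\cL$ has all the listed properties.
\end{theorem}

The hypotheses are (A1)--(A5) in Section \ref{SS:axioms}. They differ from those of the conjecture in \cite{MQR}. We assume a metric structure, shear invariance and two regularity conditions, and we do not assume any symmetry under reflection of space or time. Theorem \ref{T:main} also does not assert that a given discrete model has a scaling limit. It identifies every limit that satisfies the axioms.

\subsection{Brownian motion from symmetry}

The construction in \cite{DV24} starts from the fact that Busemann functions of $\cL$ are Brownian. This fact is inherited from Burke's theorem in solvable models, and it is false for a general microscopic model. The core of our proof is that it is forced at the fixed point.

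\begin{theorem}\label{T:BM-intro}
Every metric satisfying the hypotheses of Theorem \ref{T:main} preserves Brownian motion of some positive variance, modulo additive constants.
\end{theorem}

\subsection{Proof strategy}

Consider two geodesics from a common source to two competing targets. We attach two measures to this picture. The first records the mean \emph{bending} of the right geodesic on the event that it wins. The second records the time at which the two geodesics \emph{branch}. The proof has four steps.

The first step uses shear invariance. Mean bending vanishes for a geodesic with no competitor. By locality, it can only be generated at places where a nearly optimal path runs close to the interface between the two targets. This holds on every scale.

The second step is a maximum principle. Take an extremal constant $\gamma$ for which the branching measure dominates $\gamma$ times the bending measure, for all boundary data. Suppose the domination is strict for one configuration with finitely many targets. Then we can plant a small copy of that configuration wherever bending is generated. This improves $\gamma$, a contradiction. So the two measures are proportional.

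In the third step, proportionality becomes a heat equation for the law of the height profile, and this gives Theorem \ref{T:BM-intro}.

The last step is a Lindeberg exchange between $\cM$ and $\cL$. We measure the set of Brownian paths that lie between two barriers, and transfer the evolution from one barrier to the other in short time steps. Each step errs only where a path comes near both barriers at once. Theorem \ref{T:DZ} then finishes the proof.

\subsection{Future research directions}

\begin{problem}
Derive the tail and coalescence conditions from the other axioms.
\end{problem}

\begin{problem}
Replace $1{:}2{:}3$ scaling by scale invariance with unspecified exponents.
\end{problem}

\begin{problem}
Remove shear invariance, as in the original conjecture of \cite{MQR}.
\end{problem}

\subsection{Background and related work}

The renormalization picture of the KPZ class was proposed in \cite{CQR}. The Brownian structure of Busemann functions in $\cL$ is developed in \cite{BSS,DV24}. The landscape is a black noise \cite{HP}, so one cannot expect a metric satisfying our axioms to come with a Gaussian field in which to integrate by parts.

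The closest precedent for our bending identity is due to Gu, Quastel and Xian \cite{GQX}. They prove an integration by parts formula for $\cL$ in which coalescence of geodesics appears, by passing to the limit from the O'Connell--Yor polymer. We have no prelimit, and the existence of a single proportionality constant is the main point to prove. The use of shears is the statistical tilt symmetry of \cite{SVBO}. Improving an extremal constant is the strategy of Gwynne and Miller \cite{GM} for the uniqueness of the Liouville quantum gravity metric, and planting a configuration at a rare point is in the spirit of Kesten \cite{Kes}.

Lindeberg exchange for directed metrics was introduced in \cite{DZ}. Our Lemma \ref{L:block} uses the exponential tilting of \cite{EJS}, and it is a probabilistic form of the linear evolution of the Brownian scattering operator in \cite{MQR}.

\section{Main results in detail}\label{S:results}

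\subsection{The axioms}\label{SS:axioms}

A \textbf{directed metric} is a continuous real function $\cM$ on $\{(x,s;y,t):s<t\}$ satisfying
\[
\cM(x,r;y,t)=\max_z\,[\cM(x,r;z,s)+\cM(z,s;y,t)],\qquad r<s<t.
\]
Write $\cM_{s,t}(x,y)=\cM(x,s;y,t)$, and use $\dm$ for maximization over a shared variable. For example, $h\dm\cM_{s,t}\dm g=\max_{x,y}[h(x)+\cM_{s,t}(x,y)+g(y)]$. A \textbf{geodesic} is a continuous path along which $\cM$ is additive. A \textbf{profile} is an upper semicontinuous $h:\R\to\R\cup\{-\infty\}$ with $h\not\equiv-\infty$ and $h(x)\le a-bx^2$ for some $a,b>0$. Its support is $\{h>-\infty\}$, and $\de_z$ is the profile with support $\{z\}$ and value $0$. Set
\[
\cA(x,s;y,t)=\cM(x,s;y,t)+\frac{(x-y)^2}{t-s}.
\]
We assume that the following hold for some constants $C,c>0$.
\begin{description}
\item[(A1) Independent increments.] The restrictions of $\cM$ to disjoint time intervals are independent.
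\item[(A2) Symmetry.] The law of $\cA$ is invariant under the maps $(x,t)\mapsto(x+a+\theta t,t+b)$ of the plane, and $\cA(\sig^2x,\sig^3s;\sig^2y,\sig^3t)\eqd\sig\cA(x,s;y,t)$ as processes for every $\sig>0$.
\item[(A3) Locality.] The joint law of the restrictions of $\cM_{0,1}$ to $(-\infty,-r]^2$ and $[r,\infty)^2$ is within $Ce^{-cr}$ of the product law in total variation.
\item[(A4) Tails.] (a) There is a random $Z\ge1$ with $\P(Z>r)\le Ce^{-cr}$ such that
\[
|\cA(x,s;y,t)|\le Z+C(|x|+|y|)\qquad\text{for all }x,y\text{ and }0\le s<t\le1 .
\]
(b) For all profiles $h,g$, the variable $X=h\dm\cM_{0,1}\dm g$ satisfies $\P(|X-\E X|>r)\le Ce^{-cr}$.
\item[(A5) Coalescence.] For each $M>0$, the geodesics from $(-w,0)$ to $(-M,1)$ and from $(w,0)$ to $(M,1)$ meet with probability tending to $1$ as $w\downarrow0$. The same holds with $w$ and $M$ exchanged.
\end{description}
These geodesics exist and are almost surely unique by Section \ref{S:prelim}. The axioms are preserved by time reversal and by the rescaling in Theorem \ref{T:main}.

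\subsection{The three parts of the theorem}

Theorem \ref{T:main} is the combination of the next three statements. The first is the precise form of Theorem \ref{T:BM-intro}.

\begin{theorem}\label{T:BM}
Let $\cM$ satisfy (A1)--(A5). There is $\Gamma>0$ such that if $B$ is an independent two-sided Brownian motion of variance $2\Gamma$, then $B\dm\cM_{0,t}$ has the same increments in law as $B$, for every $t>0$.
\end{theorem}

\begin{theorem}\label{T:identify}
If $\cM$ satisfies (A1)--(A5) and $\Gamma=1$, then $\cM\eqd\cL$.
\end{theorem}

\begin{proposition}\label{P:L}
The directed landscape satisfies (A1)--(A5).
\end{proposition}

Rescaling by $\lambda$ multiplies $\Gamma$ by $\lambda^3$, so we can always arrange that $\Gamma=1$. Theorem \ref{T:BM} is proven in Sections \ref{S:bending} and \ref{S:max}, Theorem \ref{T:identify} in Section \ref{S:exchange}, and Proposition \ref{P:L} in Section \ref{S:L}.

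\section{Preliminaries}\label{S:prelim}

Fix $\cM$ satisfying (A1)--(A5). Constants $C,c$ depend only on its law unless we say otherwise. We use (A2) freely to move and rescale the other axioms.

\subsection{Geodesics and shears}

\begin{lemma}\label{L:geod}
\begin{enumerate}
\item Geodesics exist between all pairs of points. A geodesic from $(x,0)$ to $(y,1)$ stays within $C(Z+|x|+|y|)^{1/2}$ of its chord, and has H\"older-$1/2$ constant at most $C(Z^{1/2}+|x|+|y|)$.
\item For $x\le x'$ and $y\le y'$ we have the quadrangle inequality
\[
\cM_{s,t}(x,y')+\cM_{s,t}(x',y)\le\cM_{s,t}(x,y)+\cM_{s,t}(x',y').
\]
\item We have $|\cA_{0,1}(x,y)|\le Z'+C\log(2+|x|+|y|)$ for all $x,y$, where $Z'$ has an exponential tail.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose optimal points successively at dyadic times. Apply (A4)(a) to the decomposition of the distance at one, and then at two, of these times. This gives the two bounds in part 1, so the path extends to a geodesic. For part 2, the geodesics from $x$ to $y'$ and from $x'$ to $y$ meet, and we exchange their ends. Part 3 is a union bound, since $\cA_{0,1}$ is stationary in each variable.
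\end{proof}

For a continuous piecewise linear function $f$ of time, let $\cM^f$ be the directed metric with
\[
\cA^f(x+f(s),s;y+f(t),t)=\cA(x,s;y,t)
\]
whenever $f$ is affine on $[s,t]$. By (A1) and (A2), $\cM^f\eqd\cM$. Define the \textbf{bending} of a path $\pi$ by
\[
D_f\pi=2\int f'\,d\pi ,
\]
which is a finite sum. The length of $\pi+f$ in $\cM^f$ is the length of $\pi$ in $\cM$, minus $D_f\pi+\int f'^2$.

\begin{lemma}\label{L:shear}
Let $h,g$ be profiles, $X=h\dm\cM_{s,t}\dm g$, and $f(s)=f(t)=0$. Almost surely $D_f\pi$ is the same for all geodesics $\pi$ attaining $X$. It has an exponential tail, uniformly in $h,g$, and $\E[\psi(X)D_f\pi]=0$ for all bounded measurable $\psi$.
\end{lemma}

\begin{proof}
Let $X^\theta$ be the value of $X$ in $\cM^{\theta f}$. Its law does not depend on $\theta$. The function $X^\theta+\theta^2\int f'^2$ is convex, and $-D_f\pi$ is a subgradient at $0$. Its mean is differentiable, so it is almost surely differentiable at $0$. Also $|D_f\pi|\le\max(X^1,X^{-1})-X+\int f'^2$, which gives the tail by (A4)(b). Differentiating $\E\Psi(X^\theta)$ proves the last claim for smooth $\psi=\Psi'$, and a monotone class argument extends it.
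\end{proof}

In particular, the geodesic between two fixed points is almost surely unique. Every geodesic whose endpoints lie weakly to its right then stays weakly to its right.

\subsection{Planting rewards}

The goal here is to show that a thin slab can act as the identity together with prescribed point rewards.

\begin{lemma}\label{L:positive}
$\P(\cM(0,0;0,1)>0)>0$.
\end{lemma}

\begin{proof}
Otherwise $\cA\le0$ everywhere. By (A5), $\cA\not\equiv0$. So there are $w,\de>0$ such that $\cA_{0,1}<-\de$ on $[-2w,2w]^2$ with probability at least $\de$.

The geodesic from $(0,0)$ to $(0,n)$ has length $-O(n^{1/3})$ in probability. Its unit time increments therefore have squares summing to $O(n^{1/3})$, and absolute values summing to $o(n)$. So in all but $o(n)$ unit slabs, both of its endpoints are within $2w$ of a $w\Z$-valued sequence of total variation $o(n)$. There are $e^{o(n)}$ such sequences. For each of them, with probability $1-e^{-cn}$, at least $\de n/2$ of the slabs have $\cA<-\de$ on the corresponding square. The length of the geodesic is then at most $-cn$, a contradiction.
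\end{proof}

\begin{lemma}\label{L:reward}
Fix $q_1<\dots<q_m$, heights $H_i>0$ and $n\in\mathbb N$. For all small $\ep$ there is an event $E$ of positive probability, determined by $\cM$ on $[0,\ep]$, with the following property. We can couple $S\eqd\cM_{0,\ep}$ with a copy $\tilde S$ conditioned on $E$ so that, with probability at least $1-1/n$,
\begin{gather}
\tilde S(x,y)\le S(x,y)\vee\max_i\big[H_i+1/n-n(x-q_i)^2-n(y-q_i)^2\big]\quad\text{for all }x,y,\label{E:reward}\\
\max\{\tilde S(x,y):|x-q_i|,|y-q_i|\le1/n\}\ge H_i-1/n\quad\text{for all }i.\nonumber
\end{gather}
\end{lemma}

\begin{proof}
Start with one reward, of height $H$ at $0$. Let $R\to\infty$, $L=R^{1.6}$ and $E_0=\{\cM_{0,1}(0,0)>R\}$. By Lemma \ref{L:positive} and scaling, concatenating $O(R^{3/2})$ slabs gives $\P(E_0)\ge e^{-CR^{3/2}}$. So $Z\le L$ with probability $1-o(1)$ given $E_0$.

Let $\rho_k$ be the maximum of $\cM_{0,1}$ on $[-kL,kL]^2$. On $E_0\cap\{Z\le L\}$ we have $R\le\rho_k\le R^2$ for $1\le k\le2R^{0.1}$. Only $O(R^{0.01}\log R)$ of these $k$ can have $\rho_{k+2}>(1+R^{-0.01})\rho_k$. Hence for some deterministic $k\le R^{0.1}$,
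\begin{equation}\label{E:stable}
Z\le L\quad\text{and}\quad\rho_{k+2}\le(1+R^{-0.01})\rho_k
\end{equation}
with probability $1-o(1)$ given $E_0$. By pigeonhole there is an integer $\rho\in[R-1,R^2]$ such that $E=E_0\cap\{\lfloor\rho_k\rfloor=\rho\}$ has $\P(E\mid E_0)\ge R^{-3}$, and \eqref{E:stable} has probability $1-o(1)$ given $E$.

The event $E$ depends only on $[-kL,kL]^2$, and $e^{-cL}=o(\P(E))$. By two uses of (A3), we can couple the conditioned and unconditioned sheets to agree on $(-\infty,-(k+1)L]^2\cup[(k+1)L,\infty)^2$ with probability $1-o(1)$. A pair $(x,y)$ outside these quadrants and outside $[-(k+2)L,(k+2)L]^2$ has $|x-y|\ge L$ and $|x|,|y|\le(k+2)|x-y|$. There the conditioned sheet is at most $-(x-y)^2/2\le-(x^2+y^2)/(4(k+2)^2)$.

Now rescale by $\sig=H/\rho$. The central square shrinks to size $O(R^{-0.3})$, the maximum on it becomes $H+o(1)$, and the coefficient of the last parabola tends to infinity. This proves the claim for one reward and a sequence of $\ep\to0$.

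In general, compose $m$ such slabs, with a much larger $n$, and an unconditioned slab that brings the total duration to $\ep$. By Lemma \ref{L:geod}.3, thin unconditioned slabs satisfy $|\cA|\le o(1)(1+|x|+|y|)$. A path that uses one reward therefore obeys \eqref{E:reward}, and so does a path that uses two, since moving between them has diverging cost. For the lower bound, use reward $i$ and stand still in the other slabs, which agree with their unconditioned copies near $q_i$.
\end{proof}

\section{Bending and branching}\label{S:bending}

\subsection{Two measures}

A \textbf{window} is a time interval $J=[t_0,t_1]$. \textbf{Data} for $J$ consist of a profile $h$ at time $t_0$ and profiles $g_1,g_2$ at time $t_1$ that are ordered:
\[
g_1(y)+g_2(y')\ge g_1(y')+g_2(y)\qquad\text{for }y\le y'.
\]
Let $X_i=h\dm\cM_{t_0,t_1}\dm g_i$ and $\Delta=X_1-X_2$. A geodesic attaining $X_i$ is called a $g_i$-geodesic. If a $g_1$-geodesic and a $g_2$-geodesic meet, they can be chosen to agree at all earlier times. The \textbf{branching time} $T$ is the supremum of the times at which two such geodesics meet, with $T=t_0$ if there are none.

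A \textbf{weight} is a continuous piecewise linear $f\ge0$ with compact support in $(t_0,t_1)$. With $\pi$ a $g_2$-geodesic, define
\[
\mu_f(da)=\E[f(T);\,\Delta\in da],\qquad K_f(a)=\E[D_f\pi;\,\Delta<a].
\]
The measures $\mu_f$ and $K_f(a)\,da$ are linear in $f$, and they transform in the same way under the symmetries in (A2).

Put $h_t=h\dm\cM_{t_0,t}$ and $g_{i,t}=\cM_{t,t_1}\dm g_i$. By the quadrangle inequality, $g_{2,t}-g_{1,t}$ is continuous and nondecreasing for $t<t_1$. So the environment outside a subwindow provides data for that subwindow. If it contains the support of $f$, then $\mu_f$ and $K_f$ are the averages of the same quantities for these random data.

For an \textbf{offset} $a\in\R$, let $g=g_1\vee(g_2+a)$, and define $X$, $g_t$ and $g$-geodesics accordingly. The \textbf{interface} is
\[
I_t=\sup\{y:g_{1,t}(y)\ge g_{2,t}(y)+a\}\in[-\infty,\infty].
\]
The following are immediate from the definition.
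\begin{itemize}
\item From $(y,t)$ with $y>I_t$, every optimal path to $g$ stays strictly right of the interface. From $y\le I_t$, some optimal path stays weakly left of it.
\item We have $\Delta<a$ if and only if every $g$-geodesic is strictly right of $I_t$ at time $t$. In that case the $g$-geodesics are the $g_2$-geodesics.
\end{itemize}

\subsection{Bending is generated at the interface}

Let $N(t,\sig)$ be the event that $h_t(y)+g_t(y)\ge X-\sig$ for some $y$ with $|y-I_t|\le\sig^2$. Let $\wedge_{t,\sig}$ be the tent function of height $1$ on $[t-2\sig^3,t]$.

\begin{lemma}\label{L:ward}
If $[t-3\sig^3,t]\subset(t_0,t_1)$, then for all data and all $a$,
\[
|K_{\wedge_{t,\sig}}(a)|\le C\sig^{-1}\sum_{r\ge1}e^{-cr}\,\P(N(t,r\sig)).
\]
\end{lemma}

\begin{proof}
Condition on the environment outside $[t-3\sig^3,t]$, and rescale this window to $[0,3]$. Write $h,g$ for its data and $D$ for the bending against the tent on $[1,3]$. If $I_3$ is infinite then $K=0$ by Lemma \ref{L:shear}. Otherwise, shear and translate so that $I_3=0$ and $h(x)-x^2/3$ is maximal at $0$. Let $X_r$ be the optimum over paths that end in $[-r,r]$. We claim that
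\begin{equation}\label{E:decouple}
|K|\le C\big(\P(X_r=X)+e^{-cr}\big)^{1/2}\qquad\text{for all }r\ge1.
\end{equation}

Suppose that an optimal path from $h$ to some $(y,3)$ with $y\ge r$ starts at $x<-r/10$. By the quadrangle inequality, $h(x)+\cM_{0,3}(x,r)\ge h(0)+\cM_{0,3}(0,r)$. Thus $|x|r\le C(Z+|x|+r)$, which for large $r$ forces $Z\ge cr^2$. So with probability $1-Ce^{-cr}$, all these paths stay right of the geodesic from $(-r/10,0)$ to $(r,3)$, and are right of $r/5$ at times $1$ and $2$. The same holds on the left.

Let $X^+$ and $X^-$ be the optima over paths ending in $[r,\infty)$ and $(-\infty,-r]$, and let $D^+$ be the bending of the former. On the event above, $(X^+,D^+)$ is determined by $h\dm\cM_{0,1}$ and the restrictions of $\cM_{1,2},\cM_{2,3}$ to $[r/5,\infty)^2$. The analogous statement holds for $X^-$. By (A3), the law of $(X^+,D^+,X^-)$ is within $Ce^{-cr}$ of that of $(X^+,D^+,\tilde X^-)$, where $\tilde X^-$ is a conditionally independent copy of $X^-$ given $\cM_{0,1}$. By Lemma \ref{L:shear},
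\[
\E[D^+;X^+>\tilde X^-]=0.
\]
On $\{X_r<X\}$ we have $D\one(\Delta<a)=D^+\one(X^+>X^-)$. All of the bendings are bounded in $L^2$, so \eqref{E:decouple} follows.

Let $r_*$ be the least integer $r\ge1$ with $\E X_r\ge\E X-r$. For $r<r_*$, (A4)(b) gives $\P(X_r=X)\le Ce^{-cr}$. Hence $|K|\le Ce^{-cr_*}$. By Markov's inequality, $\P(X_{r_*}\ge X-2r_*)\ge1/2$, and this event implies $N(3,2r_*)$. Undoing the scaling and averaging gives the lemma.
\end{proof}

\subsection{From the interface to regular windows}

We next replace $N(t,\sig)$ by an event that depends only on the data of a window. Rescale a window to $[-1,1]$, let $\bar X=\E X$, and define the \textbf{deficit} of the segment from $(x,-1)$ to $(y,1)$ by
\[
d(x,y)=\bar X-h(x)-g(y)+(x-y)^2/2 .
\]
It is invariant under shears, and always $d\ge-C$. For continuous $g_1,g_2$, call the offset $a$ \textbf{$\beta$-regular} if $I_1$ is finite and some $x$ satisfies $d(x,I_1-1)\le\beta$ and $d(x,I_1+1)\le\beta$.

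Let $\sig_k=2^{-k}$ and $J_k(t)=[t-\sig_k^3,t+\sig_k^3]$.

\begin{lemma}\label{L:chain}
There is $\beta_0$ with the following property. Let $G_k(t)$ be the event that $a$ is $\beta_0$-regular for the data of $J_k(t)$. Suppose $J_{k_0}(t)\subset(t_0,t_1)$. Then for $n\ge k_0$,
\[
\P(N(t,\sig_n))\le C\sum_{k=k_0}^n2^{-5(n-k)}\P(G_k(t))+C'2^{-5n}.
\]
Only $C'$ depends on the data and $k_0$, and it is uniform in $t$ and in bounded $a$.
\end{lemma}

\begin{proof}
Let $\cF_k$ be generated by the environment outside $J_k(t)$, and let $\bar X_k=\E[X\mid\cF_k]$. In the units that make $J_k(t)=[-1,1]$, tile the $(x,y)$-plane by unit squares $Q$, and define the $\cF_k$-measurable quantities
\[
\beta(Q)=\inf_{(x,y)\in Q}\max\{1,\,d(x,y),\,|y-I_1|\},\qquad W_k=\sum_Q\beta(Q)^{-10}.
\]
In the same units, shear and translate so that a corner of $Q$ corresponds to the vertical axis. Let $Z(Q)$ be the maximum of $|X-\bar X_k|$, $\sup_{n\ge k}|\bar X_n-\bar X_k|$, and the variable $Z$ of (A4)(a) for this window and these coordinates. By (A4) and Doob's inequality, $Z(Q)$ has a uniform exponential tail given $\cF_k$.

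\textbf{Step 1: Parents.} Work in the units of $J_k(t)$. Suppose that $0\le\tau\le1/8$, and that $x,y$ satisfy
\begin{equation}\label{E:child}
|y-I_\tau|\le1,\qquad h_{-\tau}(x)+g_\tau(y)-\frac{(x-y)^2}{2\tau}\ge Y-1 ,
\end{equation}
where $Y=X$ or $Y=\bar X_n$ for some $n\ge k$. If $\tau=0$ we take $x=y$. Let $x',y'$ be endpoints of optimal paths from $h$ to $(x,-\tau)$ and from $(y,\tau)$ to $g$. Call the square $Q\ni(x',y')$ the \emph{parent}, and write $Z=Z(Q)$. In its coordinates $|x'|,|y'|\le1$, and \eqref{E:child} gives
\[
d(x',y')+(x-x')^2+(y-y')^2\le C(Z+|x|+|y|).
\]
Since $d\ge-C$, we get $|x|,|y|\le C\sqrt Z$ and $d(x',y')\le CZ$.

Next, let $\tilde y=y\pm2$. Take an optimal path from $(\tilde y,\tau)$ to $g$ that stays on its own side of the interface, and let $w$ be its endpoint. It does at least as well as the path to $y'$, so $g(w)+\cM_{\tau,1}(\tilde y,w)\ge g(y')-CZ$. Also $d(x',w)\ge-C$ gives $g(w)\le g(y')+CZ+(w-x')^2/2$. Hence
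\[
(w-\tilde y)^2-(w-x')^2/2\le C(Z+|w|),
\]
and so $|w|\le C\sqrt Z$. The interface is trapped between the two paths, and therefore $|I_{1/8}|,|I_1|\le C\sqrt Z$. We record three consequences.
\begin{enumerate}
\item[(i)] $\beta(Q)\le CZ(Q)$.
\item[(ii)] The offset is $CZ(Q)$-regular for $J_{k+1}(t)=[-1/8,1/8]$. Indeed, joining the points to $x'$ and $y'$ shows that $h_{-1/8}(0)+g_{1/8}(I_{1/8}\pm1/4)\ge\bar X_{k+1}-CZ$.
\item[(iii)] At most $CZ_0$ parents have $Z(Q)\le Z_0$, since their segments pass within $C\sqrt{Z_0}$ of both $I_{1/8}$ and $I_1$.
\end{enumerate}
Taking $\tau=0$ and using (i) gives $\P(N(t,\sig_k))\le C\,\E W_k$.

\textbf{Step 2: A recursion.} Let $1\le j\le n-k_0$. A square at level $n$ with $2^{j-1}\le\beta<2^j$ contains a point that satisfies \eqref{E:child} at level $k=n-j$, with $\tau=8^{-j}$. By the bound on $|x|,|y|$, a parent $Q$ has at most $C2^{4j}Z(Q)$ such children.

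Fix $Z_0$ and let $\beta_0=CZ_0$ as in (ii). By (ii) and (iii), the sum of $Z(Q)$ over parents with $Z(Q)\le Z_0$ is at most $CZ_0^2\one(G_{k+1})$. By (i), the expected sum over the other parents is at most $\eta\,\E W_k$, where $\eta\to0$ as $Z_0\to\infty$.

It remains to count the squares at level $n$ with $\beta\ge2^{n-k_0}$. As the profiles decay quadratically, the expected number of squares with $\beta\le b$ is at most $C'2^{4n}b$. So these contribute at most $C'2^{-5n}$ to $\E W_n$. Altogether,
\[
\E W_n\le C\sum_{j=1}^{n-k_0}2^{-6j}\big[Z_0^2\,\P(G_{n-j+1})+\eta\,\E W_{n-j}\big]+C'2^{-5n}.
\]
Choose $Z_0$ so that $C\eta\le1/2$. Then $\max_{k\le n}2^{5k}\E W_k\le C\max_{k\le n}2^{5k}\P(G_k)+C'$, which proves the lemma.
\end{proof}

\section{The maximum principle}\label{S:max}

\subsection{Standard data}

\textbf{Standard data} live on the window $[0,1]$. We take points $y_1<\dots<y_m$ with $m\ge2$, let $g_1$ be supported on $y_1,\dots,y_{m-1}$ with values $a_1,\dots,a_{m-1}$, and set $g_2=\de_{y_m}$. The source is $h=\de_z$, with $z$ uniform on $[0,1]$. A star denotes the average over $z$.

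\begin{proposition}\label{P:identity}
There is $\Gamma\in\R$ such that $K^*_f(a)\,da=\Gamma\mu^*_f(da)$ for all standard data and all weights $f$.
\end{proposition}

Let $\cG$ be the set of $\gamma\in\R$ for which
\[
\La_f(da):=\mu_f(da)-\gamma K_f(a)\,da
\]
is a nonnegative measure for all windows, data and weights. It is a closed interval containing $0$. The next lemma says that positivity of $\La$ spreads from a single example to all regular data.

\begin{lemma}\label{L:regen}
Let $\gamma\in\cG$, and suppose that $\La^*_f\ne0$ for some standard data and some weight. For every $\beta$ there are $c>0$ and a weight $e\le1$ on $[-1,1]$ with the following property. For all data on $[-1,1]$ and every Borel set $A$ of $\beta$-regular offsets,
\[
\La_e(A)\ge c|A|.
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\gamma$, $\beta$ and the given standard data.

\textbf{Step 1: The target.} Let $\chi(t)=1-t$ on $[0,1]$. Realize the standard problem with source $z$ in the metric $\cM^{z\chi}$, and write $a_m$ for the offset. Up to a common term, the value of sink $i$ is then
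\[
V_i(z)=\cM(0,0;y_i,1)+a_i+2zy_i .
\]
Let $z_*$ be the unique solution of $\max_{i<m}V_i(z)=V_m(z)$, and let $i_*$ be the least maximizing index there. By a change of variables, $\Delta$ has density
\begin{equation}\label{E:density}
p(a_m)=\E\,\frac{\one(0<z_*<1)}{2(y_m-y_{i_*})} .
\end{equation}
Let $f_u$ be the weight that vanishes off $[u/2,1-u/2]$, equals $1$ on $[u,1-u]$, and is linear in between. We may assume that the given weight $f$ is at most $1$. For small $u$ we have $\La^*_{f_u}\ge\La^*_f$ and $\mu^*_{f_u}\le p\,da$. So we can fix $a_m$ and $\lambda>0$ such that
\begin{equation}\label{E:slack}
p(a_m)-\gamma K^*_{f_u}(a_m)\ge4\lambda\qquad\text{for all small rational }u.
\end{equation}

Let $\cC$ be the event that all geodesics from $[-w,w]\times\{0\}$ to $[y_1-1,y_m+1]\times\{1\}$ pass through a common point after time $u$, and move less than $(y_m-y_{m-1})/4$ during $[1-u,1]$. By (A5), $\P(\cC)$ is as close to $1$ as we like if $w$ and then $u$ are small. Fix them so that \eqref{E:slack} holds, and so that restricting \eqref{E:density} to $\cC$ loses at most $\lambda$.

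\textbf{Step 2: Planting the target.} We will choose $\de$, then $H$, then $n$, and finally $\ep<0.1$. Rescale the given window to $[-1-\ep,2+\ep]$, and let $e$ correspond to $f_u$. Split $A$ into countably many sets. On each of them, a fixed shear and translation put both the interface $I$ at the top time and the point $x_0$ from the definition of regularity in $[-1,1]$. Add constants so that $h(x_0)=0$ and $\bar X=0$. Regularity and the bound $d\ge-C$ give, for some $\ell\in[1,2]$,
\begin{equation}\label{E:envelope}
g(I\pm\ell)\ge-C,\qquad g(y)\le C+(y-x_0)^2/3,\qquad h(x)\le C+(x-I-\ell)^2/3 .
\end{equation}
Below, \emph{tight} means tight uniformly over all data satisfying \eqref{E:envelope}.

First reveal the slab $[1+\ep,2+\ep]$. Let $g'$ and $I'$ be the profile and the interface at time $1+\ep$. By \eqref{E:envelope}, maximizers for $g'$ on compact sets are tight, so $g'$ is tight in $C(\R)$. For a large fixed $y$, with high probability a path from $(y,1+\ep)$ does better by ending at $I+\ell$ than anywhere left of $I$. The same holds on the other side, so $I'$ is tight. Hence for each $a$, with probability at least $1/2$ the following hold: $g'$ lies in a fixed compact subset of $C(\R)$, $g'(y)\le C+0.6y^2$, $|I'|\le C$, and the conditional mean of $X$ is at most $C$.

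Condition on this slab and keep only such offsets. It is enough to bound $\La_e$ below by a multiple of Lebesgue measure on them. Discard the countably many $a$ for which $g_{1,1+\ep}-g_{2,1+\ep}\equiv a$ on an interval.

Round to the grid $(\de/10)\Z$. We get $v$ such that $I'-v$ is within $\de/10$ of $(y_{m-1}+y_m)/2$, and $\hat g_i$ within $\de/10$ of $g'(v+y_i)$. There is a bounded number of possible outcomes. Split the offsets accordingly, let $A$ now denote one class, and translate so that $v=0$.

Use Lemma \ref{L:reward}, with parameter $n$, to plant a reward $H$ at $0$ in the slab $[-\ep,0]$, and rewards $H+a_i-\hat g_i$ at the points $y_i$ in the slab $[1,1+\ep]$. Let $E$ be the resulting event. Extend $\chi$ linearly to vanish at time $-1-\ep$, and by zero after time $1$. For $z\in[0,1]$, the problem in $\cM^{z\chi}$ is the problem in $\cM$ with the term $-zD_\chi\pi$ added to each path. We call this the $z$-problem.

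\emph{Claim.} We can choose $H,n,\ep$ so that for each $a\in A$, the following event $\cE$ has probability at least $1-\de$ given $E$. For all $z\in[0,1]$, every $g$-geodesic $\pi$ of the $z$-problem satisfies
\[
|\pi(0)|\le\de,\qquad|\pi(1)-y_i|\le\de,\qquad|\pi(1+\ep)-y_i|\le\de
\]
for some $i$ with $V_i(z)\ge\max_jV_j(z)-\de$.

To see this, couple the two reward slabs with unconditioned ones. In each of these slabs, bound the step of a path by one of the terms in \eqref{E:reward}.
\begin{itemize}
\item If both bounds are unconditioned, the value is at most the optimum of the unconditioned $z$-problem. Up to a bounded term this optimum is convex in $z$, and at $z=0,1$ it is tight from above by (A4)(b). So its supremum over $z$ is tight from above.
\item Suppose that exactly one bound is a reward. By \eqref{E:envelope} and the bound on $g'$, the unconditioned profiles on both sides of that slab are at most a tight constant plus $Cx^2$, uniformly in $z$. For large $n$, the value is at most $H$ plus a tight term.
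\item Suppose that both bounds are rewards, the upper one being at $y_i$. The profile at time $-\ep$ is tight in $C(\R)$, uniformly in $z$. As $n\to\infty$, the best such value is within $\de/5$ of $2H+V_i(z)$ plus a tight term that does not depend on $i$. Paths close to this bound have their endpoints in the two slabs close to $0$ and $y_i$. By the second part of Lemma \ref{L:reward}, the bound is nearly attained.
\end{itemize}
Taking $H$ and then $n$ large proves the claim. Note that the geodesic is right of the interface exactly when $i=m$.

\textbf{Step 3: Evaluating $\La$.} Let $\bbQ$ be the law of $\cM^{z\chi}$, where $\cM$ is conditioned on $E$ and $z$ is uniform on $[0,1]$. Then $\bbQ\le\P/\P(E)$. Under $\bbQ$, the window $[0,1]$ has its usual law and is independent of the outside. Since $\gamma\in\cG$, every outside configuration contributes a nonnegative measure. Therefore
\begin{equation}\label{E:dominate}
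\La_e(A)\ge\P(E)\,\La^{\bbQ}_e(A).
\end{equation}

For almost every $z$, the maximizer of $V_i(z)$ is unique. As $\de\to0$, all geodesics whose endpoints are within $\de$ of $(0,0)$ and $(y_m,1)$ converge to the unique geodesic between these points. Also $D_e\chi=0$, and bendings are bounded in $L^2$. So $K^{\bbQ}_e(a)\to K^*_{f_u}(a_m)$ as $\de\to0$, uniformly in the data and in $a\in A$.

For the branching measure, $\Delta(z)$ is Lipschitz in $z$. The area formula gives
\begin{equation}\label{E:area}
\mu_e^{\bbQ}(A)\ge\int_A\E\Big[\sum_{z:\Delta(z)=a}\frac{e(T(z))}{|\Delta'(z)|}\ \Big|\ E\Big]\,da .
\end{equation}
For almost every $a$, both $X_1$ and $X_2$ are differentiable at every root. We sum only over such roots with $\Delta'\ne0$.

Work on $\cE\cap\cC\cap\{0<z_*<1\}$, with $\de$ small enough in terms of the function $V$. Then $\Delta\ge a$ slightly left of $z_*$ and $\Delta<a$ slightly right of it, so there is a root close to $z_*$. At this root, the $g_1$-geodesics and $g_2$-geodesics are all $g$-geodesics. The former pass near some $y_i$ with $i_*\le i<m$, and the latter pass near $y_m$. By the definition of $\cC$ we have $T\in[u,1-u]$, so $e(T)=1$. Choose the two geodesics $\pi_1,\pi_2$ to agree before time $u$. Then
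\[
0<|\Delta'(z)|=|D_\chi\pi_1-D_\chi\pi_2|=2(\pi_2(1)-\pi_1(1))\le2(y_m-y_{i_*})+4\de .
\]
So for small $\de$, the integrand in \eqref{E:area} is at least $p(a_m)-2\lambda$, uniformly in the data. With \eqref{E:slack}, this gives $\La^{\bbQ}_e(A)\ge\lambda|A|$ for a fixed small $\de$. There are only finitely many events $E$ up to translation, so \eqref{E:dominate} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:identity}]
Let $\gamma$ be as in Lemma \ref{L:regen}. We show that there is $C$ such that
\begin{equation}\label{E:improve}
|K_f(a)|\,da\le C\La_f(da)
\end{equation}
for all windows, data and weights. Fix these, and fix a bounded $\phi\ge0$ with compact support. Let $e_{t,k}$ be the weight from Lemma \ref{L:regen} for $\beta_0$, rescaled to $J_k(t)$. That lemma gives
\[
\sig_k^{-1}\int\phi(a)\P(G_k(t))\,da\le C\La_{e_{t,k}}(\phi).
\]
As $t$ runs over a grid of mesh $2\sig_k^3$, the windows $J_k(t)$ do not overlap. So $\sum_tf(t)e_{t,k}\le f+o(1)\tilde f$ for a fixed weight $\tilde f$. Using $\La\ge0$ and integrating over the position of the grid,
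\[
\limsup_{k\to\infty}\sig_k^{-4}\iint\phi(a)f(t)\P(G_k(t))\,dt\,da\le C\La_f(\phi).
\]
By Lemma \ref{L:chain} and the monotonicity of $N(t,\sig)$ in $\sig$,
\begin{equation}\label{E:near}
\limsup_{\sig\to0}\sig^{-4}\iint\phi(a)f(t)\P(N(t,\sig))\,dt\,da\le C\La_f(\phi).
\end{equation}
Summation by parts and Lemma \ref{L:geod}.1 show that $\sig^{-3}\int f(t)D_{\wedge_{t,\sig}}\pi\,dt\to D_f\pi$ in $L^1$. Combining this with Lemma \ref{L:ward} and \eqref{E:near}, and using that $\sum_rr^4e^{-cr}<\infty$, we obtain \eqref{E:improve}.

By \eqref{E:improve}, $\gamma\pm1/C\in\cG$, so $\gamma$ is an interior point of $\cG$. Consequently, at a boundary point $\gamma$ of $\cG$ we have $\mu^*_f=\gamma K^*_f\,da$ for all standard data. By (A5), $\mu^*_f$ is not always zero. So $\gamma\ne0$, and we take $\Gamma=1/\gamma$. If $\cG$ has no boundary point then $K\equiv0$, and we take $\Gamma=0$.
\end{proof}

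\subsection{Brownian motion}

\begin{proof}[Proof of Theorem \ref{T:BM}]
\textbf{Step 1: A heat equation.} Take standard data with $y_m=y_{m-1}+x$, and let $\Phi$ be smooth with compact support. Integrating Proposition \ref{P:identity} against $\Phi''$ gives
\[
-\E[\Phi'(\Delta)D_f\pi]=\Gamma\,\E[\Phi''(\Delta)f(T)].
\]
By continuity, this also holds for the function $f$ that rises linearly from $f(0)=0$ to $f(1-\ep)=1$ and falls linearly to $f(1)=0$. With $v_\ep=(\pi(1)-\pi(1-\ep))/\ep$, it reads
\begin{equation}\label{E:velocity}
2\,\E[\Phi'(\Delta)v_\ep]=\Gamma\,\E[\Phi''(\Delta)T]+2\,\E[\Phi'(\Delta)(y_m-z)]+o(1)\qquad\text{as }\ep\to0 .
\end{equation}

Define $\hat\Delta$ like $\Delta$, except that $X_2$ uses for its last step the function $w\mapsto\hat\cA(w)-(y_m-w)^2/\ep$. Here $\hat\cA$ is an independent copy of $\cA_{1-\ep,1}(\cdot,0)$. Then $\hat\Delta$ is locally Lipschitz in $x$ with derivative $2\hat v_\ep$, where $\hat v_\ep$ is the analogue of $v_\ep$.

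Let $x$ range over a compact subset of $(0,\infty)$. With probability $1-O(e^{-c/\ep})$, the geodesics move less than $x/4$ in the last slab. By (A3), the laws of $(\hat\Delta,\hat v_\ep)$ and $(\Delta,v_\ep)$ then differ in total variation by less than any power of $\ep$. Integrate \eqref{E:velocity} in $x$ and let $\ep\to0$. We get, in integrated form,
\begin{equation}\label{E:heat}
\frac{d}{dx}\E\Phi(\Delta)=\Gamma\,\E[\Phi''(\Delta)T]+2\,\E[\Phi'(\Delta)(y_m-z)].
\end{equation}
By bounded convergence, this extends to $x=0$ and to $\Phi(\Delta)=e^{i\xi\Delta}$.

\textbf{Step 2: Tightness.} Consider the geodesic from $(z,0)$ to $(y,1)$ with $|y|\le1$. The difference $v_{2\ep}-v_\ep$ is a quarter of its bending against the tent on $[1-2\ep,1]$. Lemma \ref{L:shear}, scaling and a sum over dyadic scales give
\begin{equation}\label{E:slope}
\|v_\ep\|_p\le C_p\ep^{-1/3}.
\end{equation}
By (A4)(b), $\cM(z,0;y,1)$ is within $C_p\ep^{1/3}$ in $L^p$ of its conditional mean given the environment before time $1-\ep$. As in Step 1, the $y$-derivative of this mean is $-2$ times the conditional mean of $v_\ep$. Taking $\ep=|y-y'|^{3/2}$, we see that the increment between $y$ and $y'$ has $L^p$ norm at most $C_p|y-y'|^{1/2}$. So as $\sig\to0$, the processes
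\[
b^\sig(y)=\sig^{-1}[\cM(z,0;\sig^2y,1)-\cM(z,0;0,1)]
\]
are tight in $C(\R)$. Let $b$ be a subsequential limit.

\textbf{Step 3: The limit.} Apply \eqref{E:heat} with points $\sig^2y_i$, values $\sig a_i$, and $\Phi(\Delta)=e^{i\xi\Delta/\sig}$. By the second half of (A5), used on a thin slab below time $1$, we have $T\to1$ in probability. After rescaling, the last term in \eqref{E:heat} is $O(\sig)$. Hence
\[
\Delta_x=\max_{i<m}[b(y_i)+a_i]-b(y_{m-1}+x)\qquad\text{satisfies}\qquad\E e^{i\xi\Delta_x}=e^{-\Gamma\xi^2x}\,\E e^{i\xi\Delta_0}.
\]
Thus $\Gamma\ge0$, and $\Delta_x$ has the law of $\Delta_0$ plus an independent $N(0,2\Gamma x)$ variable. Now $\Delta_0$ involves only $m-1$ points. As a function of the $a_i$, the probability $\P(\Delta_x\le0)$ is the joint distribution function of the increments $b(y_i)-b(y_m)$. Brownian motion satisfies the same recursion. By induction on $m$, $b$ is a Brownian motion of variance $2\Gamma$.

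\textbf{Step 4: Invariance.} Up to an additive constant, $b^\sig$ is obtained by applying an independent copy of $\cM_{0,1}$ to the rescaled profile at time $1-\sig^3$. By scaling, that profile also converges to $b$. The maximizers are tight by \eqref{E:slope}. Passing to the limit proves the invariance for $t=1$, and scaling gives all $t$.

Finally, suppose that $\Gamma=0$. Then $\max_x\cM_{0,1}(x,y)$ does not depend on $y$, so by (A3) it is a deterministic constant $v$. Composition and scaling give $2v=2^{1/3}v$, so $v=0$. This contradicts Lemma \ref{L:positive}.
\end{proof}

\section{From Brownian motion to the directed landscape}\label{S:exchange}

In this section we prove Theorem \ref{T:identify}. Let $\Gamma=1$. By Proposition \ref{P:L} and the invariance of Brownian motion for the KPZ fixed point \cite{MQR}, the landscape $\cL$ satisfies the same assumptions as $\cM$.

\subsection{What a slab does to a block}

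\begin{lemma}\label{L:block}
Let $h$ be a Brownian motion of variance $2$, let $\hat h=h\dm\cM_{0,1}$, and suppose that $2r\le b-a\le r^{10}$. The law of
\[
\big(h(b)-h(a),\ (\hat h-h(a))|_{[a+r,b-r]}\big)
\]
changes by at most $Ce^{-cr}$ in total variation when $\cM$ is replaced by $\cL$.
\end{lemma}

\begin{proof}
Let $U=\hat h(a+r)-h(a)$ and $U'=h(b)-\hat h(b-r)$, and let $Y$ be the increments of $\hat h$ on $[a+r,b-r]$. The pair in the lemma is a function of $(U,Y,U')$, and $Y$ is Brownian for both metrics.

With probability $1-Ce^{-cr}$, the maximizers for $\hat h(x)$ with $x\in[a-r,b+r]$ are all within $r/10$ of $x$. So by (A3), the three variables
\[
h(a)-\hat h(a-r),\qquad(U,Y,U'),\qquad\hat h(b+r)-h(b)
\]
are independent up to $Ce^{-cr}$ in total variation. Let $\ka,\ka'$ be complex numbers of modulus at most a small $\ka_0$. The exponential moments below are at most $Ce^{C\ka_0^2r}$, so we may factorize them up to errors $O(e^{-cr})$. We write $\approx$ for equality up to such errors.

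Set $M_r(\ka)=\E e^{\ka(\hat h(r)-h(0))}$ and $M'_r(\ka)=\E e^{\ka(h(0)-\hat h(-r))}$. Since $\hat h$ is Brownian, for all $F$ with $|F|\le1$,
\[
M'_r(\ka)M_r(\ka)\approx e^{2r\ka^2},\qquad
M'_r(\ka)M_r(\ka')\,\E[e^{\ka U+\ka'U'}F(Y)]\approx e^{2r\ka^2+2r\ka'^2}\,\E F(Y).
\]
Therefore
\begin{equation}\label{E:factor}
\E[e^{\ka U+\ka'U'}F(Y)]\approx M_r(\ka)M'_r(\ka')\,\E F(Y).
\end{equation}
Also $M_{r+u}(\ka)\approx e^{u\ka^2}M_r(\ka)$ for $u\in[0,1]$. So there is an analytic function $m$ with $m(0)=1$, $M_r\approx e^{r\ka^2}m$ and $M'_r\approx e^{r\ka^2}/m$.

To find $m$, take $[a,b]=[-r,r]$ and real $\ka,\ka'$. The factor $e^{\ka'(U+U')}=e^{\ka'(h(r)-h(-r))}$ gives $h$ a drift $2\ka'$ on $[-r,r]$. By shear invariance, under this drift $U$ has the law of $\hat h(\ka')-h(-r)+\ka'^2+2\ka'r$ without drift, up to the usual error. Hence
\[
\E e^{(\ka+\ka')U+\ka'U'}\approx e^{2r\ka'^2+\ka\ka'^2+2r\ka\ka'}M_{r+\ka'}(\ka).
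\]
Comparing with \eqref{E:factor} gives $m(\ka+\ka')=m(\ka)m(\ka')e^{\ka\ka'(\ka+\ka')}$. Thus $m(\ka)=e^{\ka^3/3+v\ka}$, where $v=\E[\hat h(0)-h(0)]$. Invariance and scaling give $2v=2^{1/3}v$, so $v=0$. In particular, the right side of \eqref{E:factor} is the same for $\cM$ and $\cL$, up to $O(e^{-cr})$.

Finally, split off the Gaussian increments of $h$ on $[a,a+r/2]$ and $[b-r/2,b]$ from $U$ and $U'$. Up to $Ce^{-cr}$, they are independent of $Y$ and of the remainders. Apply \eqref{E:factor} to the remainders, with $r/2$ in place of $r$ and with imaginary $\ka,\ka'$. The Gaussian factors make frequencies larger than $\ka_0$ negligible. By Fourier inversion, at each point the conditional density of $(U,U')$ given $Y$ is within $Ce^{-cr}$ in $L^1$ of a function that depends on neither $Y$ nor the metric. Since $|U|,|U'|\le r$ with probability $1-Ce^{-cr}$, the lemma follows.
\end{proof}

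\subsection{Exchanging a slab inside a corridor}

Let $\bbW$ be the law of a Brownian motion $h$ of variance $2$ with $h(0)$ distributed according to Lebesgue measure. For functions $f,g$ of space, define the volume of the corridor between $f$ and $-g$ by
\[
V(f,g)=\bbW(f<h<-g)=V(g,f).
\]
We need one more property of the landscape:
\begin{equation}\label{E:reverse}
\E V(f,\cL_{0,t}\dm g)=\E V(\cL_{0,t}\dm f,g).
\end{equation}
Indeed, consider the TASEP height function started from a simple random walk with uniformly distributed height. Its time reversal, with the sign of the height changed, is the same process. TASEP converges to the KPZ fixed point \cite{MQR}, whose evolution is $h\mapsto h\dm\cL_{0,t}$ \cite{NQR}. So under $\bbW$, the pairs $(h,h\dm\cL_{0,t})$ and $(-(h\dm\cL_{0,t}),-h)$ have the same distribution, and this is \eqref{E:reverse}.

By Theorem \ref{T:BM} for the time reversal of $\cM$, the map $g\mapsto\cM_{0,t}\dm g$ preserves a Brownian motion $B$ of some positive variance. Let $\nu_\cM$ be the law of $B(x)-|x|+\xi$, where $\xi$ is an independent standard normal. Define $\nu_\cL$ in the same way.

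\begin{lemma}\label{L:step}
Let $f_0,g_0$ be independent, with bounded densities with respect to $\nu_\cL,\nu_\cM$. Let $f=\cL_{0,u}\dm f_0$ and $g=\cM_{0,v}\dm g_0$. Then uniformly in $u,v\in[0,1]$, with all metrics independent,
\[
\E V(f,\cM_{0,\ep}\dm g)=\E V(f,\cL_{0,\ep}\dm g)+O(\ep^{1.1}).
\]
\end{lemma}

\begin{proof}
Each side is the measure of $\{f<h,\ \hat h<-g\}$, where $\hat h$ is the evolution of $h$ through the slab of duration $\ep$. Call an error \emph{negligible} if it is smaller than every power of $\ep$. Set
\[
L=\log^4(1/\ep),\qquad r=\ep^{0.66},\qquad\ell=\ep^{0.62},\qquad\eta=\ep^{0.3}.
\]
Up to negligible errors, we may restrict $\bbW$ to $|h(-2L)|\le L/4$, and both constraints then hold automatically outside $[-L,L]$. When bounding errors, we may take $f_0,g_0$ to have the laws $\nu_\cL,\nu_\cM$.

\textbf{Step 1: Brownian comparison.} Let $D$ be a union of at most $100$ intervals of bounded length, and let $D'$ be its $w$-neighbourhood, where $w=\log^{2/3}(1/\ep)$. The maximizers defining $g|_D$ lie in $D'$, except with the negligible probability $O(e^{-cw^2})$. Removing the drift of $g_0$ on $D'$ is a Cameron--Martin shift, whose density has $L^{100}$ norm $e^{O(w)}=\ep^{-o(1)}$.

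After this shift, $g|_D$ agrees with $\cM_{0,v}\dm B+\xi$, plus a deterministic constant on each component of $D'$. This process has Brownian increments. The same applies to $f$. By H\"older's inequality, an event involving $h$, $f|_D$ and $g|_D$ that has measure $p$ in the Brownian model has measure at most $\ep^{-o(1)}p^{0.99}$, up to a negligible error.

In particular, we may assume that on $[-2L,2L]$ the functions $f,g,h$ oscillate by at most $\ep^{-0.001}\sqrt{s}$ over any distance $s\ge\ep$. We may also assume that $|\hat h-h|\le\ep^{0.33}$ there.

\textbf{Step 2: Narrow corridors.} Suppose that $f+g\ge-\eta$ somewhere in $[-2L,2L]$, and that both constraints hold. Let $\eta'=\ep^{0.299}$. At some point $x\in\eta^2\Z$, both $h-f$ and $-g-h$ are $O(\eta')$. On $[x-1,x+1]$, both are at least $-C\eta'$.

In the Brownian model, the conditions at $x$ have measure $O(\eta'^2)$, by integrating over the height of $h$ and over $\xi$. On each side of $x$, each of the two conditions on increments has probability $O(\eta')$. One is increasing in the increments of $h$ and the other is decreasing, so by Harris' inequality they hold together with probability $O(\eta'^2)$. The total is at most
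\[
\ep^{-o(1)}\eta^{-2}(\eta'^6)^{0.99}=O(\ep^{1.1}).
\]
So we may restrict to pairs $(f,g)$ with $f+g<-\eta$ on $[-2L,2L]$.

\textbf{Step 3: Cutting gaps.} For $i\in\Z/100\Z$, let $A_i$ be the union of the \emph{gaps} $(j\ell-r,j\ell+r)$ with $j\equiv i$. For a set $P$ of residues, let $U_P$ be the event that $\hat h<-g$ outside $\bigcup_{i\in P}A_i$. Then
\[
\Big|\sum_P(-1)^{|P|}\one(U_P)\Big|=\one(\hat h<-g\text{ off all the gaps, and this fails in every }A_i).
\]
On the event on the right, $h+g\le C\rho$ on $[-2L,2L]$, where $\rho=\ep^{0.329}$. Also $h+g\ge-C\rho$ at $100$ distinct points of $\ell\Z\cap[-L-1,L+1]$.

Take a union bound over the unit intervals containing these points, and apply Step 1 to their neighbourhoods. Integrating over the height of $h$ costs $\ep^{-o(1)}$. Now scan the grid points of these intervals from left to right. Each time that $h+g\ge-C\rho$, it must stay below $C\rho$ for a further distance $\ell$. By the strong Markov property, this has conditional probability $O(\rho/\sqrt\ell)=O(\ep^{0.019})$. So the event has measure $O(\ep^{1.8})$. It remains to compare the measures of $U_P\cap\{f<h\}$ for nonempty $P$.

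\textbf{Step 4: Blocks.} Fix $f$, $g$ and $P\ne\emptyset$. The centres of the gaps in $\bigcup_{i\in P}A_i$ divide the line into blocks of length between $\ell$ and $100\ell$. Call a block \emph{high} if $h+g>-\eta/2$ at its left endpoint. We have $\ep^{-0.001}\sqrt\ell\ll\eta$ and $f+g<-\eta$. So $f<h$ holds automatically on high blocks, and $\hat h<-g$ holds automatically on the others.

Up to a negligible error, our event therefore asks for $\hat h<-g$ on each high block $[a,b]$ trimmed to $[a+r,b-r]$, and for $f<h$ on each other block. By (A3), the increments of $h$ on the different blocks, together with $\hat h-h(a)$ on the trimmed blocks, are independent up to a negligible error. Reveal the blocks from left to right. The type of each block is known before it is revealed. On a block that is not high, the metric plays no role. On a high block, Lemma \ref{L:block} applies after rescaling, with margin $\ep^{-1/150}$. So the measure of $U_P\cap\{f<h\}$ is the same for the two metrics, up to a negligible error.
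\end{proof}

\begin{proof}[Proof of Theorem \ref{T:identify}]
Let $\ep=1/n$ and $V_j=\E V(\cL_{0,j\ep}\dm f_0,\cM_{0,1-j\ep}\dm g_0)$, with $f_0,g_0$ as in Lemma \ref{L:step}. That lemma and \eqref{E:reverse} give $V_{j+1}=V_j+O(\ep^{1.1})$. Sum over $j$, let $n\to\infty$, and use \eqref{E:reverse} once more:
\begin{equation}\label{E:corridor}
\E V(f_0,\cM_{0,1}\dm g_0)=\E V(f_0,\cL_{0,1}\dm g_0).
\end{equation}
The densities are arbitrary, so \eqref{E:corridor} holds for $\nu_\cL\otimes\nu_\cM$-almost every pair $(f_0,g_0)$.

Let $f$ be finitely supported. With positive $\nu_\cL$-probability, $f_0$ is within $1/n$ of $\max_y[f(y)-n|x-y|]$ on $[-n,n]$, and is below $-|x|/2$ elsewhere. The same holds for $\nu_\cM$. With $B$ a Brownian motion of variance $2$, we can write
\[
\E V(f_0,\cM_{0,1}\dm g_0)=\E\big[\max(f_0-B)+B\dm\cM_{0,1}\dm g_0\big]_- .
\]
By dominated convergence, \eqref{E:corridor} extends to all finitely supported $f,g$. In other words,
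\[
\int_{\{h>f\}}\P(h\dm\cM_{0,1}\dm g<0)\,\bbW(dh)=\int_{\{h>f\}}\P(h\dm\cL_{0,1}\dm g<0)\,\bbW(dh)<\infty .
\]
The sets $\{h>f\}$ form a generating $\pi$-system, so the integrands agree for $\bbW$-almost every $h$. Letting $g$ run over rational data, we get $h\dm\cM_{0,1}\eqd h\dm\cL_{0,1}$ for almost every $h$. Approximating as above extends this to all finitely supported $h$, and (A2) extends it to all time intervals. Theorem \ref{T:DZ} now gives $\cM\eqd\cL$.
\end{proof}

\section{The directed landscape satisfies the axioms}\label{S:L}

\begin{proof}[Proof of Proposition \ref{P:L}]
Axioms (A1) and (A2) are part of Definition 10.1 and Lemma 10.2 in \cite{DOV}. Corollary 10.7 there bounds $|\cA|$ on $0\le s<t\le1$ by $R\log^2(3+|x|+|y|)$, where $\P(R>r)\le Ce^{-cr^{3/2}}$. This gives (A4)(a).

\textbf{Locality.} Poisson last passage percolation converges to $\cL$ together with its geodesics \cite{DV21}. In that model, passage times confined to the left and right half-planes are independent. Suppose that the geodesics from $(\pm r,0)$ to $(\pm r,1)$ stay in their half-planes. By monotonicity, confinement then has no effect on $(-\infty,-r]^2$ or on $[r,\infty)^2$. In the limit, this event has probability at least $1-Ce^{-cr}$. Total variation distance is lower semicontinuous under weak convergence, so (A3) holds.

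\textbf{Coalescence.} By \cite[Theorem 1]{BGH}, the set of $y$ for which geodesics from $(\pm M,0)$ to $(y,1)$ can meet only at time $1$ has Hausdorff dimension $1/2$. By shear invariance, it almost surely omits $0$. So the geodesics to $(0,1)$ share a final segment. As $w\to0$, the geodesics to $(\pm w,1)$ converge to them, and convergent geodesics eventually overlap with their limit on all but an arbitrarily short set of times \cite[Proposition 3.5]{D27}. This gives one half of (A5). The other half follows by flip symmetry.

\textbf{Concentration.} By monotone approximation, it suffices to prove (A4)(b) for finitely supported $h,g$. Write $X=\max_u[Y(u)+\cA(u)]$, where $\cA=\cA_{0,1}$ and $Y(x,y)=h(x)+g(y)-(x-y)^2$. Each $\cA(u)$ has the GUE Tracy--Widom law, whose upper tail satisfies
\[
\bar F(m)\sim\frac{e^{-4m^{3/2}/3}}{16\pi m^{3/2}}.
\]
For each unit square $Q$ meeting the support of $Y$, let $u_Q$ maximize $Y$ on $Q$. Choose $r$ so that the numbers $m_Q=r-Y(u_Q)$ satisfy $\sum_Q\bar F(m_Q)=\bar F(10)$. Then $m_Q\ge10$.

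The H\"older-$1/3$ constant of $\cA$ on $Q$ has an exponential tail \cite[Proposition 10.5]{DOV}. A union bound over a grid of mesh $m^{-9}$ gives $\P(\max_Q\cA>m)\le C\bar F(m-2)$. Hence
\begin{equation}\label{E:upper}
\P(X>r+k)\le C\sum_Q\bar F(m_Q+k-2)\le Ce^{-k},\qquad k\ge2 .
\end{equation}

For a lower bound we need a decorrelation estimate. Let $d=|u-u'|$ be large. The segments corresponding to $u$ and $u'$ are at least $d^{1/2}$ apart outside a time interval of length $Cd^{-1/2}$. Replace $\cL$ on this interval by the parabola, and confine each path at the ends of the interval to within $d^{1/4}$ of its segment. By Lemma \ref{L:geod}, this changes $\cA(u)$ and $\cA(u')$ by at most $d^{-c}$, with probability $1-Ce^{-d^c}$. By (A3) on the remaining time intervals, the modified variables are independent up to $Ce^{-d^c}$ in total variation. So there is $C_0$ such that if $m\ge m'\ge10$ and $d>m^{C_0}$, then
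\begin{equation}\label{E:far}
\P(\cA(u)>m-1,\ \cA(u')>m'-1)\le C\bar F(m-1)\bar F(m'-1).
\end{equation}

Let $w_Q=\bar F(m_Q)/\bar F(m_Q-1)\le Ce^{-\sqrt{m_Q}}$, and let $\Sigma=\sum_Qw_Q\one(\cA(u_Q)>m_Q-1)$. Then $\E\Sigma=\bar F(10)$. In $\E\Sigma^2$, the pairs covered by \eqref{E:far} contribute at most $C$. The other pairs, ordered so that $m_Q\ge m_{Q'}$, contribute at most
\[
C\sum_{Q'}w_{Q'}\sum_{j\ge0}(m_{Q'}+j+1)^{2C_0}\bar F(m_{Q'}+j)\le C\sum_{Q'}\bar F(m_{Q'})\le C.
\]
By the second moment method, $\P(X>r-1)\ge\P(\Sigma>0)\ge c$.

Finally, $X$ is a limit in law of Brownian last passage values \cite{DOV}, which are convex functions of Gaussian variables. So its distribution function $F$ is log-concave \cite{Pre}. We have $F(r-1)\le1-c$, and by \eqref{E:upper}, $F(r+k_0)\ge1-c/2$ for a constant $k_0$. Log-concavity gives $F(r-k)\le Ce^{-ck}$. Together with \eqref{E:upper}, this proves (A4)(b).
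\end{proof}

\end{document}
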